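\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\def\R{\mathbb{R}}
\def\pa{\partial}
\def\ep{\epsilon}
\def\om{\omega}
\def\ga{\gamma}
\def\la{\lambda}
\def\les{\lesssim}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cK{\mathcal{K}}
\def\cR{\mathcal{R}}
\def\fq{\mathfrak{q}}
\def\fb{\mathfrak{b}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]

\begin{document}

\title{Dispersion and scattering for large solutions of the relativistic Vlasov--Maxwell system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the long time dynamics of the relativistic Vlasov--Maxwell system in $\R^{1+3}$, with any number of species and with no assumption of smallness, symmetry or neutrality. We prove that all finite energy solutions disperse: the particle density tends to zero and the electromagnetic energy leaves the interior of the light cone. For data with finite weighted energy the decay is polynomial, and each species has an asymptotic velocity distribution. For localized data the field energy in the interior decays at the sharp rate $t^{-1}$, the rescaled field converges weakly to a superposition of boosted Coulomb fields, and the field scatters to a free Maxwell field in $H^{-s}$ for every $s>0$. The results apply to global classical solutions and to the DiPerna--Lions weak solutions, which exist for all data.
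\end{abstract}

\section{Introduction}

This paper concerns the behavior as $t\to\infty$ of a collisionless plasma in $\R^{1+3}$, governed by the relativistic Vlasov--Maxwell system
\begin{equation}\label{eq:RVM}
\begin{split}
&\pa_tf_a+\hat p\cdot\nabla_xf_a+\kappa_a(E+\hat p\times B)\cdot\nabla_pf_a=0,\\
&\pa_tE-\nabla\times B=-j,\quad \pa_tB+\nabla\times E=0,\quad \nabla\cdot E=\rho,\quad \nabla\cdot B=0,\\
&(\rho,j)=\sum_a\kappa_a\int_{\R^3}(1,\hat p)f_a\,dp,\qquad p^0=\sqrt{1+|p|^2},\quad \hat p=p/p^0 .
\end{split}
\end{equation}
The index $a$ runs over finitely many species. Here $f_a(t,x,p)\geq0$ is the density of rest mass, $p$ is the momentum per unit mass, and $\kappa_a\in\R$ is the ratio of charge to mass.

Global weak solutions for large data were constructed by DiPerna--Lions \cite{DL}; see Rein \cite{Rein04} for a treatment of the relativistic system. Glassey--Strauss \cite{GS86} showed that a classical solution persists as long as its momentum support stays bounded. These results do not describe the solution at large times.

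Such a description is available in perturbative regimes. Decay was proved for small data by Glassey--Strauss \cite{GS87}, for nearly neutral data by Glassey--Schaeffer \cite{GSch}, and near a given decaying solution by Rein \cite{Rein90}. Bigorgne \cite{Big20} and Wang \cite{Wang} removed the support restrictions from the small data theory, and Wei--Yang \cite{WY} allowed a large field together with a small particle density. For small densities, Bigorgne \cite{Big25} and Pankavich--Ben-Artzi \cite{PB} proved modified scattering. There the field inside the light cone is asymptotically self-similar, and its profile is determined by the limiting momentum distribution.

Much less is known for large data. In the nonrelativistic electrostatic approximation, the Vlasov--Poisson system, Illner--Rein \cite{IR} and Perthame \cite{Per} found a pseudoconformal identity. It shows that $\|E\|_{L^2}^2$ decays like $t^{-1}$ and that the density tends to zero. For relativistic plasmas there are dilation identities, going back to Glassey--Strauss \cite{GS84}, and Horst \cite{Horst} obtained decay under spherical symmetry, where there is no radiation. In a lower dimensional version of \eqref{eq:RVM} the charge density need not decay at all \cite{GPS}. To our knowledge it has remained open whether a general large solution of \eqref{eq:RVM} disperses, at what rate it does so, and whether its field is asymptotically free.

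Our purpose is to answer these questions. The approach comes from the work of Yang \cite{Yang} on defocusing semilinear wave equations. He observed that the $r$-weighted multipliers of Dafermos--Rodnianski \cite{DR} need no smallness when the nonlinear terms enter with a favorable sign. They then force the energy away from the light cone to decay, and scattering follows. For a plasma the Lorentz force drops out of the multiplier identities, but the rest mass contributes a term of the wrong sign. We show that this term is dominated by the divergence of the mass current weighted by proper time.

\subsection{Statement of the main results}

Write $r=|x|$, $\om=x/r$, $F=(E,B)$, $f=\sum_af_a$ and $n=\int f\,dp$. The subscripts $r$ and $\perp$ denote the components of a vector along $\om$ and orthogonal to $\om$. Put
\[
y=\frac{x}{\max\{t,r\}},\qquad
\cG[F]=|F|^2-2\om\cdot(E\times B)=E_r^2+B_r^2+|E_\perp+\om\times B|^2 .
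\]
Thus $y=x/t$ inside the light cone, and $\cG[F]$ measures the part of the field which is not outgoing radiation.

Let $e_0=\int p^0f(0,x,p)\,dp+\frac12|F(0,x)|^2$ be the initial energy density, and define
\[
\cE_\ga=\int_{\R^3}(1+|x|)^\ga e_0\,dx,\qquad \cR(t)=\int_{\R^3}\frac{|x|}{t+|x|}\,e_0\,dx .
\]
We say that the data have \emph{finite energy} if they satisfy the two constraints in \eqref{eq:RVM}, $\cE_0<\infty$, and $\Lambda=\sum_a\|f_a(0)\|_{L^\infty}<\infty$. In that case $\cR(t)\to0$ as $t\to\infty$. Moreover $\cR(t)\le t^{-\ga}\cE_\ga$ for $0\le\ga\le1$.

A nonzero total charge $q=\int\rho(0,x)\,dx$ forces $\cE_1=\infty$. We therefore call finite energy data \emph{localized} if, for some $R\geq1$,
\[
f(0,x,p)=0\ \text{ for }|x|\geq R,\qquad
\int_{|x|>R}|x|\,|F(0)-F_C|^2dx<\infty,\qquad F_C=\Big(\frac{q\,x}{4\pi r^3},0\Big).
\]

We work with \emph{admissible} solutions (Definition \ref{def:adm}). These are weak solutions which obey the local conservation laws up to a radiation defect. Every global classical solution of finite energy whose momentum support is bounded on bounded time intervals is admissible.

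For $|v|,|z|<1$ let $F_v=(E_v,v\times E_v)$, where
\[
E_v(z)=\frac{(1-|v|^2)(z-v)}{4\pi\big((1-v\cdot z)^2-(1-|v|^2)(1-|z|^2)\big)^{3/2}} .
\]
This is the field at time $1$ of a unit charge moving along the line $x=tv$. Finally, let $\mathbf U(t)$ be the unitary group on $L^2(\R^3;\R^6)$ generated by $(E,B)\mapsto(\nabla\times B,-\nabla\times E)$.

\begin{Thm}\label{thm:main}
For all finite energy data the system \eqref{eq:RVM} has an admissible solution on $t\geq0$. Every admissible solution has the following properties.
\begin{itemize}
\item For all $t\geq1$, with an absolute constant $C$,
\begin{gather}
\int_{\R^3}\frac{|t-r||F|^2+t\,\cG[F]}{t+r}\,dx+\iint p^0|\hat p-y|^2f\,dp\,dx\le C\cR(t),\label{eq:disp}\\
\|n(t)\|_{L^{4/3}(\R^3)}\le C\big(\Lambda\,\cE_0^2\,\cR(t)\big)^{1/4}.\label{eq:dens}
\end{gather}

\item If $\cE_\ga<\infty$ for some $0<\ga\le1$, there are measures $\mu_a\geq0$ on $\{|v|<1\}$ such that
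\begin{equation}\label{eq:vel}
\Big|\iint\psi(y,\hat p)f_a(t)\,dp\,dx-\int\psi(v,v)\,d\mu_a(v)\Big|\le C\,\mathrm{Lip}(\psi)\,t^{-\ga/2},\qquad t\geq1,
\end{equation}
for all Lipschitz functions $\psi$. Here $C$ depends only on $\ga$ and $\cE_\ga$.

\item Suppose the data are localized. Then, with constants depending on the data, \eqref{eq:disp} and \eqref{eq:dens} hold with $\cR(t)$ replaced by $t^{-1}$, and \eqref{eq:vel} holds with $\ga=1$. In addition,
\begin{equation}\label{eq:flux}
\sup_{t\geq0}\int_{|t-r|\geq U}|F|^2dx\le\frac CU\quad(U\geq1),\qquad
\int_0^\infty\!\!\iint_{r<t}|\hat p-y|^2f\,dp\,dx\,dt\le C .
\end{equation}
With $\sigma=\sum_a\kappa_a\mu_a$, as $t\to\infty$,
\begin{equation}\label{eq:profile}
t^2F(t,tz)\rightharpoonup F_\infty(z)=\int F_v(z)\,d\sigma(v)\quad\text{weakly in }L^2_{loc}(\{|z|<1\}).
\end{equation}
Finally there is $F_+=(E_+,B_+)\in L^2$, with $\nabla\cdot E_+=\nabla\cdot B_+=0$, such that
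\begin{equation}\label{eq:scat}
\lim_{t\to\infty}\|F(t)-\mathbf U(t)F_+\|_{H^{-s}}=0\qquad\text{for all }s>0 .
\end{equation}
If the momentum support of $f$ is bounded uniformly in time, \eqref{eq:scat} also holds with $s=0$.
\end{itemize}
\end{Thm}

Some comments on the theorem follow.

\begin{remark}
By \eqref{eq:dens} and \eqref{eq:disp}, the mass and the field energy in any ball of fixed radius, with arbitrary center, tend to zero, provided in the case of the field that the center stays in $\{r\le ct\}$ for some $c<1$. In particular no nontrivial admissible solution is time periodic, and no lump of plasma can confine itself by its own fields.
\end{remark}

\begin{remark}
The rate $t^{-1}$ is sharp. For localized data, \eqref{eq:flux} gives $\int_{r\le ct}|F|^2dx\le C_ct^{-1}$ for each $c<1$. On the other hand $\nabla\cdot E_\infty=\sigma$ in the unit ball. So if $\sigma\neq0$, then \eqref{eq:profile} gives
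\[
\liminf_{t\to\infty}\ t\int_{r\le ct}|F|^2dx\geq\int_{|z|\le c}|F_\infty|^2dz>0
\]
for $c$ close to $1$. This applies to every localized solution with $q\neq0$, because $\sigma$ has total mass $q$.
\end{remark}

\begin{remark}
Since $E_\infty\in L^2_{loc}$, the measure $\sigma$ has no atoms. If the $\kappa_a$ are all positive or all negative, it follows that no positive amount of mass shares a single asymptotic velocity.
\end{remark}

\begin{remark}
We do not address the regularity or uniqueness of weak solutions. Nor do we prove pointwise decay, or convergence of $f$ along modified characteristics, both of which are known for small data. Without a bound on the momenta we have not been able to take $s=0$ in \eqref{eq:scat}.
\end{remark}

The proof rests on the multiplier
\[
X=\tfrac12(t+r)(\pa_t+\pa_r)+\tfrac12|t-r|(\pa_t-\pa_r),
\]
which is the $r$-weighted multiplier with exponent one, combined with the corresponding weight in $t-r$. From its energy current we subtract the mass current multiplied by the Lorentzian length of $X$. The result is still a causal vector field, and its divergence is nonpositive. In the nonrelativistic limit this is the identity of \cite{IR,Per}.

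The resulting estimate confines the field energy to a bounded distance from the light cone. In that region the ordinary energy flux shows that the transverse current is integrable in spacetime, and this gives scattering. The use of the flux through cones to prove scattering near the light cone is familiar for semilinear waves; see Shen \cite{Shen}.

Section 2 recalls the conservation laws and constructs admissible solutions. Section 3 proves the weighted energy estimates. Section 4 derives the decay estimates and the asymptotic velocity distributions. The last section establishes \eqref{eq:profile} and \eqref{eq:scat}.

\section{Preliminaries and energy method}

Greek indices run from $0$ to $3$, and repeated indices are summed. We write $A\les B$ for $A\le CB$. The mass currents and the stress tensors are
\begin{gather*}
N_a^\mu=\int p^\mu f_a\frac{dp}{p^0},\qquad N=\sum_aN_a,\qquad
T_f^{\mu\nu}=\int p^\mu p^\nu f\frac{dp}{p^0},\qquad T=T_f+T_F,\\
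T_F^{00}=\tfrac12|F|^2,\qquad T_F^{0i}=T_F^{i0}=(E\times B)^i,\qquad
T_F^{ij}=\tfrac12|F|^2\delta_{ij}-E_iE_j-B_iB_j .
\end{gather*}

Call a covector $\xi=(\xi_0,\vec\xi)$ \emph{causal} if $\xi_0\geq|\vec\xi|$. A symmetric tensor $Z$ satisfies the dominant energy condition if $Z^{\mu\nu}\xi_\mu\zeta_\nu\geq0$ for all causal $\xi,\zeta$. Both $T_f$ and $T_F$ do. Let $\cK$ be the closed convex cone of those $Z$ which in addition satisfy $Z^{00}=\sum_iZ^{ii}$. Then $T_F\in\cK$, while
\[
T_f^{00}-\sum_iT_f^{ii}=\theta:=\int f\frac{dp}{p^0}.
\]
Put $Z^\perp=\sum_iZ^{ii}-Z^{ij}\om_i\om_j$. Taking $\xi=(1,\om)$ and $\zeta=(1,-\om)$ shows that $Z^\perp\geq0$ for $Z\in\cK$. Also $T_f^\perp\geq0$ and $T_F^\perp=E_r^2+B_r^2$.

\begin{Def}\label{def:adm}
A distributional solution of \eqref{eq:RVM} on $t\geq0$ with finite energy data is \emph{admissible} if the following hold.
\begin{itemize}
\item[(a)] The functions $f_a(t)$ and $F(t)$ are weakly continuous in $t$ with values in $L^2$, and they attain the data. Moreover $0\le f_a\le\|f_a(0)\|_{L^\infty}$ and $\sup_t\int T^{00}dx<\infty$.
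\item[(b)] There is a $\cK$-valued measure $D$, belonging to $L^\infty_t$ with values in finite measures on $\R^3$, such that $\Theta=T+D$ satisfies
\begin{equation}\label{eq:cons}
\iint\Theta^{\mu\nu}\pa_\mu\varphi+\int T^{0\nu}(0)\varphi(0)=0,\qquad
\iint N_a^\mu\pa_\mu\varphi+\int N_a^0(0)\varphi(0)=0
\end{equation}
for all $\varphi\in C_c^\infty([0,\infty)\times\R^3)$.
\end{itemize}
\end{Def}

For classical solutions $D=0$. In general \eqref{eq:cons} implies that $\int\Theta^{00}dx=\cE_0$ for almost every $t$. Hence $\int T^{00}dx\le\cE_0$ for every $t$. The mass of each species is conserved. Since $|\vec N|\le N^0$, the spatial support of $f$ spreads with speed at most one.

We need one elementary inequality. Splitting the integral at $p^0=P$ and optimizing in $P$ gives
\begin{equation}\label{eq:43}
\Big\|\int|g|\,dp\Big\|_{L^{4/3}_x}\les\|g\|_{L^\infty}^{1/4}\|p^0g\|_{L^1}^{3/4}.
\end{equation}

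Throughout, $\eta\geq0$ is an even smooth function of integral one supported in the unit ball, and $\eta_\ep=\ep^{-3}\eta(\cdot/\ep)$.

\begin{Prop}\label{prop:exist}
For all finite energy data there is an admissible solution.
\end{Prop}

\begin{proof}
Regularize \eqref{eq:RVM} by replacing $F$ with $\eta_\ep*F$ in the Vlasov equations, and $J=(\rho,j)$ with $\eta_\ep*J$ in Maxwell's equations. Choose nonnegative $f_a^\ep(0)\in C_c^\infty$, bounded by $\|f_a(0)\|_{L^\infty}$ and converging to $f_a(0)$ in $L^1(p^0dp\,dx)$. Put
\[
F^\ep(0)=\eta_\ep*\big(F(0)+(\nabla\Delta^{-1}(\rho^\ep(0)-\rho(0)),0)\big).
\]
The regularized constraints hold. By \eqref{eq:43} we have $\rho^\ep(0)\to\rho(0)$ in $L^{6/5}$, so $F^\ep(0)\to F(0)$ in $L^2$.

We use the following result of \cite{DL}, in the relativistic form of \cite{Rein04}; its proof does not depend on the number of species. The regularized system has global smooth solutions, which conserve $\|f^\ep_a\|_{L^\infty}$ and the energy $\int(T^{00}_{f^\ep}+T^{00}_{F^\ep})dx$. Along a sequence $\ep\to0$ they converge weakly in $L^2_{loc}$ to a distributional solution of \eqref{eq:RVM} satisfying (a).

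It remains to check (b). By the energy bound, moments of $f_a^\ep$ with weights that are $o(p^0)$ converge weakly. This gives the law for $N_a$.

Pass to a subsequence along which $T_{f^\ep}+T_{F^\ep}$ converges to a measure $\Theta$. We have $T_{F^\ep}-T_F-T_{F^\ep-F}\rightharpoonup0$, and $T_{F^\ep-F}\in\cK$. Next split $T_{f^\ep}$ by a cutoff at $p^0\approx P$. The low part converges to the corresponding part of $T_f$. The high part satisfies the dominant energy condition, and its trace is $O(P^{-2})$ in $L^\infty_tL^1_x$. Letting $P\to\infty$, we conclude that $D=\Theta-T$ is $\cK$-valued.

Finally let $\mathcal L(F,J)=(j\cdot E,\ \rho E+j\times B)$. Then
\[
\pa_\mu(T_{f^\ep}+T_{F^\ep})^{\mu\nu}=\mathcal L^\nu(\eta_\ep*F^\ep,J^\ep)-\mathcal L^\nu(F^\ep,\eta_\ep*J^\ep).
\]
Test with $\varphi$ and use that $\eta$ is even. At each time the right side contributes at most a constant times
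\[
\|F^\ep\|_{L^2}\|\eta_\ep*(\varphi J^\ep)-\varphi\,\eta_\ep*J^\ep\|_{L^2}
\les\ep\|\nabla\varphi\|_{L^\infty}\|F^\ep\|_{L^2}\|\eta_\ep\|_{L^{4/3}}\|J^\ep\|_{L^{4/3}} .
\]
By \eqref{eq:43} this is $O(\ep^{1/4})$, and \eqref{eq:cons} follows.
\end{proof}

From now on the solution is any admissible solution.

\section{The weighted energy estimates}

The multiplier $X=\max\{t,r\}\pa_t+\min\{t,r\}\pa_r$ corresponds to the causal covector
\[
\xi=(\max\{t,r\},\,-\min\{t,r\}\,\om),
\]
which is Lipschitz on $t\geq0$. Define
\[
\tau=\sqrt{(t^2-r^2)_+},\qquad \ell=p^\nu\xi_\nu,\qquad
P^\mu=\Theta^{\mu\nu}\xi_\nu-\tau N^\mu .
\]

Inside the cone, $(y,\tau/t)$ and $(\hat p,1/p^0)$ are unit vectors in $\R^4$. Hence
\begin{equation}\label{eq:square}
\ell-\tau=tp^0-x\cdot p-\tau=\frac{tp^0}2\Big(|\hat p-y|^2+\Big(\frac1{p^0}-\frac\tau t\Big)^2\Big),\qquad r<t .
\end{equation}
For $r\geq t$ we have $\ell=rp^0(1-\frac tr\hat p_r)\geq\frac12rp^0(1-\hat p_r)$ and $|\hat p-\om|^2\le2(1-\hat p_r)$. So in both regions
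\begin{equation}\label{eq:coerc}
\ell-\tau\geq\tfrac14\max\{t,r\}\,p^0|\hat p-y|^2 .
\end{equation}

We can write
\[
P^\mu=\int(\ell-\tau)p^\mu f\frac{dp}{p^0}+(T_F+D)^{\mu\nu}\xi_\nu .
\]
By \eqref{eq:coerc} and the dominant energy condition, $|\vec P|\le P^0$. Moreover $P^0\geq\fq$, where
\begin{equation}\label{eq:q}
\fq=\int(\ell-\tau)f\,dp+\tfrac12|t-r||F|^2+\tfrac12\min\{t,r\}\,\cG[F].
\end{equation}
Define also
\[
\fb=\frac12\int|\hat p-y|^2f\,dp\quad(r<t),\qquad \fb=\frac tr(E_r^2+B_r^2)\quad(r>t).
\]

\begin{Prop}\label{prop:weighted}
Let $\la\geq1$ and $\chi(t,r)=\la/(\la+t+\sqrt{1+r^2})$. For every $t\geq0$,
\begin{equation}\label{eq:weighted}
\int\chi\,\fq(t)\,dx+\int_0^t\!\!\int\chi\,\fb\,dx\,ds\le\int\chi(0,r)\,r\,e_0\,dx .
\end{equation}
\end{Prop}

\begin{proof}
For a symmetric tensor $Z$, direct computation gives
\begin{equation}\label{eq:deform}
Z^{\mu\nu}\pa_\mu\xi_\nu=Z^{00}-\sum_iZ^{ii}\quad(r<t),\qquad
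Z^{\mu\nu}\pa_\mu\xi_\nu=-\frac trZ^\perp\quad(r>t).
\end{equation}
For each fixed $Z\in\cK$ this is nonpositive almost everywhere. It therefore stays nonpositive when $\xi$ is replaced by a spacetime mollification $\xi^\delta$, taken one-sided in $t$.

Use $\varphi\xi^\delta_\nu$, with $\varphi\geq0$, as test functions in \eqref{eq:cons}. The term $D^{\mu\nu}\pa_\mu\xi^\delta_\nu$ has a sign and can be dropped. The terms containing $T$ converge as $\delta\to0$ by dominated convergence. Thus, in the sense of distributions,
\[
\pa_\mu(\Theta^{\mu\nu}\xi_\nu)\le\theta\,\mathbf 1_{r<t}-\frac tr(E_r^2+B_r^2)\,\mathbf 1_{r>t},
\]
with initial density $re_0$. The term $\theta$ is the unfavorable contribution of the rest mass.

Next, $(\tau-\delta)_+$ is locally Lipschitz and vanishes at $t=0$. Conservation of mass gives
\[
\pa_\mu\big((\tau-\delta)_+N^\mu\big)=\mathbf 1_{\tau>\delta}\int\frac\ell\tau f\frac{dp}{p^0}.
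\]
Subtract this from the previous inequality and let $\delta\to0$, using monotone convergence. By \eqref{eq:square} and $\tau\le t$, inside the cone
\[
\int\frac{\ell}{\tau}f\frac{dp}{p^0}-\theta=\int\frac{\ell-\tau}{\tau}f\frac{dp}{p^0}\geq\frac12\int|\hat p-y|^2f\,dp .
\]
We conclude that $\pa_\mu P^\mu\le-\fb$, with $P^0=re_0$ at $t=0$.

Let $\chi'\geq0$ be a smooth nonincreasing function of $t+\sqrt{1+r^2}$ which vanishes for large arguments. Then $P^\mu\pa_\mu\chi'\le0$, because $|\vec P|\le P^0$. Testing with $\chi'$ times a cutoff in time gives \eqref{eq:weighted}, with $\chi'$ in place of $\chi$, for almost every $t$.

The density $\fq$ is the sum of a nonnegative linear functional of $f$ and a nonnegative quadratic form in $F$, both with continuous coefficients. By weak lower semicontinuity the inequality holds for every $t$. Now let $\chi'$ increase to $\chi$.
\end{proof}

For localized data with $q\neq0$, both sides of \eqref{eq:weighted} diverge as $\la\to\infty$. The divergent parts cancel. Put
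\[
\tilde F=F-F_C\mathbf 1_{r>t+R},
\]
and let $\tilde\fq\geq0$ be defined by \eqref{eq:q} with $\tilde F$ in place of $F$.

\begin{Prop}\label{prop:local}
For localized data and every $t\geq0$,
\begin{equation}\label{eq:local}
\int\tilde\fq(t)\,dx+\int_0^t\!\!\int_{r<s}\fb\,dx\,ds\le\int\tilde\fq(0)\,dx+\frac{q^2}{8\pi}<\infty .
\end{equation}
\end{Prop}

\begin{proof}
Write $c_0=q^2/8\pi$, and let $S_r$ be the sphere of radius $r$. There are no particles in $r>t+R$. By Gauss's law, $\int_{S_r}E_r=q$ for almost every such $r$, so $\tilde E_r$ has mean zero on $S_r$. The radial field $F_C$ does not affect $\om\cdot(E\times B)$. Since $\fq=\frac r2|F|^2-t\,\om\cdot(E\times B)$ in this region, we obtain
\begin{equation}\label{eq:coulomb}
\int_{S_r}\fq=\int_{S_r}\tilde\fq+\frac{c_0}r,\qquad \int_{S_r}\fb\geq\frac{2c_0t}{r^3},\qquad r>t+R .
\end{equation}
Inserting this in \eqref{eq:weighted} gives
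\[
\int\chi\tilde\fq(t)\,dx+\int_0^t\!\!\int_{r<s}\chi\fb\,dx\,ds\le\int\tilde\fq(0)\,dx+c_0I_\la,
\]
where
\[
I_\la=\int_R^\infty\chi(0,r)\frac{dr}r-\int_{t+R}^\infty\chi(t,r)\frac{dr}r-\int_0^t\!\!\int_{s+R}^\infty\chi(s,r)\frac{2s}{r^3}\,dr\,ds .
\]
We have $0\le\chi(0,r)-\chi(t,r)\le t\la(\la+r)^{-2}$. The integral of this bound against $dr/r$ over $r\geq1$ tends to zero as $\la\to\infty$. Hence
\[
\lim_{\la\to\infty}I_\la=\log\frac{t+R}R-\int_0^t\frac{s\,ds}{(s+R)^2}=\frac t{t+R}\le1 .
\]
Monotone convergence now gives \eqref{eq:local}.
\end{proof}

\section{Quantitative decay and the asymptotic velocities}

Fix $t\geq1$ and take $\la=t$ in \eqref{eq:weighted}. Then $\chi(t,r)\geq t/(4\max\{t,r\})$ and $\chi(0,r)\le t/(t+r)$, so
\begin{equation}\label{eq:qdecay}
\int\frac{\fq(t)}{\max\{t,r\}}\,dx\le4\cR(t).
\end{equation}
For localized data, \eqref{eq:local} and \eqref{eq:coulomb} bound the left side by
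\[
t^{-1}\int\tilde\fq(t)\,dx+c_0\int_{t+R}^\infty r^{-2}dr\les t^{-1}.
\]
Since $\cG[F]\le2|F|^2$ and $t\le|t-r|+\min\{t,r\}$, we get from \eqref{eq:coerc} and \eqref{eq:q} that
\[
\fq\gtrsim|t-r||F|^2+t\,\cG[F]+\max\{t,r\}\int p^0|\hat p-y|^2f\,dp .
\]
This proves \eqref{eq:disp} and its version for localized data.

The second bound in \eqref{eq:flux} is contained in \eqref{eq:local}. The first follows from $\int|t-r||\tilde F|^2dx\les1$ together with $\int_{r\geq U}|F_C|^2dx\les U^{-1}$.

We turn to the density. At a fixed point $(t,x)$ with $n>0$, put
\[
e=\int p^0f\,dp,\qquad k=\int p^0|\hat p-y|^2f\,dp .
\]
For $K,\delta>0$ consider the set $A=\{p:\ p^0\le K,\ p^0|\hat p-y|^2\le\delta\}$. A sphere meets a ball of radius $b$ in a set of area at most $4\pi b^2$. On a sphere $|p|=\text{const}$ the map $p\mapsto\hat p$ is a dilation by $1/p^0$. So $A$ meets this sphere in a set of area at most $4\pi p^0\delta$, and $|A|\les K^2\delta$. Therefore
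\[
n\le C\Lambda K^2\delta+\frac eK+\frac k\delta .
\]
Choosing $K=4e/n$ and $\delta=4k/n$ gives $n^4\les\Lambda e^2k$. By H\"older's inequality,
\[
\int n^{4/3}dx\les\Lambda^{1/3}\Big(\int e\,dx\Big)^{2/3}\Big(\int k\,dx\Big)^{1/3},
\]
and \eqref{eq:dens} follows from \eqref{eq:disp}.

Now suppose that $\cE_\ga<\infty$, or that the data are localized and $\ga=1$. The total mass is at most $\cE_0$, so \eqref{eq:disp} gives
\begin{equation}\label{eq:hubble}
\iint|\hat p-y|f\,dp\,dx\les t^{-\ga/2}.
\end{equation}
The function $y$ is Lipschitz for $t\geq1$. Its derivative $(\pa_t+\hat p\cdot\nabla_x)y$ equals $(\hat p-y)/t$ for $r<t$, and it equals $\hat p_\perp/r$ for $r>t$. In both cases its length is at most $|\hat p-y|/t$.

Test the law for $N_a$ with $\varphi(y)$, where $\varphi\in C^1$. The cutoff at spatial infinity can be removed because the mass is finite. For $1\le t_1<t_2$ we get
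\[
\Big|\Big[\iint\varphi(y)f_a\,dp\,dx\Big]_{t_1}^{t_2}\Big|\les\mathrm{Lip}(\varphi)\int_{t_1}^{t_2}t^{-1-\ga/2}dt\les\mathrm{Lip}(\varphi)\,t_1^{-\ga/2}.
\]
Thus the distribution of $y$ under $f_a(t)\,dp\,dx$ converges at the rate $t^{-\ga/2}$ to a measure $\mu_a$ of the same mass on the closed unit ball. Together with \eqref{eq:hubble} this gives \eqref{eq:vel}.

In particular the distribution of $\hat p$ converges to $\mu_a$. By lower semicontinuity,
\[
\int(1-|v|^2)^{-1/2}d\mu_a\le\liminf_{t\to\infty}\iint p^0f_a\,dp\,dx\le\cE_0 .
\]
So $\mu_a$ gives no mass to the unit sphere.

\section{Proof of the scattering results}

In this section the data are localized, and $f$ is supported in $r\le t+R$.

We first prove \eqref{eq:profile}. Put $F^\la(t,x)=\la^2F(\la t,\la x)$ and $j^\la(t,x)=\la^3j(\la t,\la x)$. For $c<1$, \eqref{eq:flux} shows that $F^\la(1)$ is bounded in $L^2(\{r\le c\})$ as $\la\to\infty$. So it suffices to identify the limit in distributions.

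Let $G(1)\in C_c^\infty(\{r<1\})$, and let $G(t)=\mathbf U(t-1)G(1)$, with electric part $G_E$. It is smooth and has compact support for $0\le t\le1$. Maxwell's equations give
\begin{equation}\label{eq:dual}
\int F^\la(1)\cdot G(1)\,dx=\int F^\la(0)\cdot G(0)\,dx-\int_0^1\!\!\int j^\la\cdot G_E\,dx\,dt .
\end{equation}

For $K>0$ and $R'>R$, the Cauchy--Schwarz inequality gives
\[
\int_{r\le K}|F^\la(0)-F_C|\,dx=\frac1\la\int_{r\le\la K}|F(0)-F_C|\,dx
\le\frac{C_{R'}}\la+CK\Big(\int_{r>R'}r|F(0)-F_C|^2dx\Big)^{1/2}.
\]
Hence $F^\la(0)\to F_C$ in $L^1_{loc}$.

On the support of $f(\la t)$ we have $|x/(\la t)-y|\le R/(\la t)$. So by \eqref{eq:vel}, for each $t>0$,
\[
\int j^\la(t)\cdot G_E(t)\,dx=\sum_a\kappa_a\iint\hat p\cdot G_E(t,x/\la)f_a(\la t)\,dp\,dx\longrightarrow\int v\cdot G_E(t,tv)\,d\sigma(v),
\]
and the convergence is bounded. As $\sigma$ has total mass $q$, the right side of \eqref{eq:dual} tends to
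\[
\int\Big(\int\frac{x}{4\pi r^3}\cdot G_E(0,x)\,dx-\int_0^1v\cdot G_E(t,tv)\,dt\Big)d\sigma(v).
\]

The bracket is the pairing of $G(1)$ with the field at time $1$ of a unit charge that rests at the origin for $t\le0$ and then moves with velocity $v$. By the Li\'enard--Wiechert formula \cite[Ch.~14]{Jackson}, this field equals $F_v$ in $r<1$, since there the retarded time is positive. The fields $F_v$ are bounded in $L^1(\{r\le c\})$, uniformly in $|v|<1$. Fubini's theorem now gives \eqref{eq:profile}.

The scattering statement is a consequence of the next result.

\begin{Prop}\label{prop:scat}
Fix $0<\ep\le1$ and put $F_\ep=\eta_\ep*F$. Then $\mathbf U(-t)F_\ep(t)$ converges in $L^2$ as $t\to\infty$.
\end{Prop}

\begin{proof}
Fix $U\geq R+1$. We first estimate the current near the light cone. Let $w$ be smooth and nondecreasing, with $w'\geq1$ on $[-U-1,U+1]$, with $w=0$ on $(-\infty,-3U]$, and with $w$ constant on $[3U,\infty)$. For $t>3U$ the function $w(t-r)$ is smooth. Testing the law for $\Theta^{\mu0}$ with it gives
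\[
\int_{4U}^\infty\!\!\int w'(t-r)\,(\Theta^{00}-\Theta^{0i}\om_i)\le\cE_0\sup w .
\]
The contributions of $T_F$ and $D$ are nonnegative. Consequently
\[
h(t)=\iint_{r\geq t-U-1}(p^0-p_r)f\,dp\,dx
\]
is integrable on $[4U,\infty)$. Since
\[
p^0-p_r=\frac{1+|p_\perp|^2}{p^0+p_r}\geq\frac{1+|p_\perp|^2}{2p^0}\geq|\hat p_\perp|,
\]
we obtain
\[
\int_{r\geq t-U-1}|j_\perp|\,dx\les h(t),\qquad
\int_{r\geq t-U-1}|j|\,dx\les\int_{r\geq t-U-1}n\,dx\le(2\cE_0h(t))^{1/2}.
\]

Let $j_\ep=\eta_\ep*j$. For $t\geq4U$ and $r\geq t-U$, the direction $\om$ varies by $O(t^{-1})$ over a unit ball. Young's inequality then gives
\begin{equation}\label{eq:current}
\|(j_\ep)_\perp\|_{L^2(r\geq t-U)}\le C_\ep\big(h+t^{-1}h^{1/2}\big),\qquad
\|j_\ep\|^2_{L^2(r\geq t-U)}\le C_\ep h .
\end{equation}
Both right sides are integrable on $[4U,\infty)$.

Next we compare $F_\ep$ with a free field. For $t\geq t_0\geq4U$ put
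\[
G(t)=\mathbf U(t-t_0)F_\ep(t_0),\qquad H(t)=F_\ep(t)-G(t).
\]
The field $H$ is smooth in $x$, vanishes at $t_0$, and solves the Maxwell evolution equations with current $j_\ep$. For $u\le U$, Poynting's identity gives
\[
\int_{r\geq t-u}|H(t)|^2dx+\int_{t_0}^t\!\int_{S_{s-u}}\cG[H]\,ds=-2\int_{t_0}^t\!\int_{r\geq s-u}j_\ep\cdot H_E\,dx\,ds .
\]
Let $A$ be the supremum of the left side over $u\le U$ and $t_0\le t\le t_1$. It is finite.

The current $j_\ep$ vanishes for $s-r<-R-1$. The radial component of $H_E$ is controlled by $\cG[H]$, so integrating the flux in $u$ gives
\[
\int_{t_0}^{t_1}\!\!\int_{-R-1\le s-r\le U}|(H_E)_r|^2dx\,ds\le2UA .
\]
Splitting $j_\ep\cdot H_E$ into its transverse and radial parts, we find
\[
A\le2A^{1/2}\Big(\int_{t_0}^\infty\|(j_\ep)_\perp\|_{L^2(r\geq s-U)}ds
+\Big(2U\int_{t_0}^\infty\|j_\ep\|^2_{L^2(r\geq s-U)}ds\Big)^{1/2}\Big).
\]
The time $t_1$ is arbitrary, so by \eqref{eq:current}
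\begin{equation}\label{eq:ext}
\delta(t_0):=\sup_{t\geq t_0}\|H(t)\|_{L^2(r\geq t-U)}\longrightarrow0\qquad\text{as }t_0\to\infty .
\end{equation}

It remains to treat the region $r\le t-U$. By \eqref{eq:flux},
\begin{equation}\label{eq:int}
\|F_\ep(t)\|_{L^2(r\le t-U)}\le CU^{-1/2},
\end{equation}
with $C$ independent of $U$ and $t$. Combining \eqref{eq:ext} and \eqref{eq:int}, for $t\geq t_0$ we have
\begin{equation}\label{eq:norms}
\|F_\ep(t)\|_{L^2}-\delta(t_0)-CU^{-1/2}\le\|G(t)\|_{L^2(r\geq t-U)}\le\|G(t)\|_{L^2}=\|F_\ep(t_0)\|_{L^2}.
\end{equation}
Take the upper limit in $t$, then the lower limit in $t_0$, and then let $U\to\infty$. This shows that $\|F_\ep(t)\|_{L^2}$ converges as $t\to\infty$.

Returning to \eqref{eq:norms}, the free field $G$ must then have almost all of its norm in $r\geq t-U$:
\[
\limsup_{t_0\to\infty}\ \sup_{t\geq t_0}\|G(t)\|^2_{L^2(r\le t-U)}\les U^{-1/2}.
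\]
Together with \eqref{eq:ext} and \eqref{eq:int} this yields
\[
\limsup_{t_0\to\infty}\ \sup_{t\geq t_0}\|\mathbf U(-t)F_\ep(t)-\mathbf U(-t_0)F_\ep(t_0)\|_{L^2}\les U^{-1/4}.
\]
As $U$ is arbitrary, the proposition follows.
\end{proof}

For $0<s\le1$ we have $\|F(t)-F_\ep(t)\|_{H^{-s}}\les\ep^s\cE_0^{1/2}$ uniformly in $t$, and $\mathbf U(t)$ is unitary on $H^{-s}$. By Proposition \ref{prop:scat}, $\mathbf U(-t)F(t)$ therefore converges in $H^{-s}$ for every $s>0$. The limit $F_+$ lies in $L^2$ by the energy bound.

The group $\mathbf U$ leaves $\nabla\cdot E$ and $\nabla\cdot B$ unchanged, and $\rho(t)\to0$ in $L^{4/3}$ by \eqref{eq:dens}. Hence $E_+$ and $B_+$ are divergence free. This proves \eqref{eq:scat}.

Suppose finally that $|\hat p|\le c<1$ on the support of $f$. Then $|\vec N|\le cN^0$, so $f$ is supported in $r\le R+ct$. For $t_0$ large, the current vanishes in $\{t\geq t_0,\ r\geq t-U\}$. By finite speed of propagation, \eqref{eq:ext} then holds for the unmollified field, with $\delta(t_0)=0$. The rest of the proof of Proposition \ref{prop:scat} applies to $F$ itself and gives convergence in $L^2$. This completes the proof of Theorem \ref{thm:main}.

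\end{document}
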